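\documentclass[journal,draftclsnofoot,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{condition}{Condition}
\newtheorem{construction}{Construction}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{A Polynomial Lower Bound for Graph Secret Sharing via Cartesian Product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A secret sharing scheme for a graph gives a share to each vertex, such that the two ends of any edge can recover the secret while an independent set learns nothing about it. Linear schemes are known to need shares of polynomial size for some graphs. For general schemes, however, the best lower bound on the {\it information ratio} (i.e., the size of the largest share divided by the size of the secret) of an $n$-vertex graph has been $\Omega(\log n)$ since the 1990s, and it has been open whether every graph admits ratio $n^{o(1)}$. In this paper, we answer this question in the negative. We construct explicit graphs with information ratio $\Omega(n^{1/3})$, and describe them by the Cartesian product of arrays and the notion of star row, introduced by Wang, Cheng, Wan and Caire for coded caching. More precisely, for every $d\geq 3$ we obtain a $d$-regular bipartite graph on fewer than $6d^3$ vertices whose information ratio is exactly $(d+1)/2$, the largest possible value for degree $d$. All earlier graphs with this ratio have exponentially many vertices. The lower bound holds for nonlinear schemes and secrets of any length, and tolerates a small constant error and leakage. It also implies that fully robust conditional disclosure of secrets on $\ell$-bit inputs needs messages of size $\Omega(2^{\ell/3})$ per secret bit.
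\end{abstract}

\section{Introduction}
Secret sharing protects a secret by distributing it among several parties, so that only certain coalitions can recover it. It was introduced by Shamir \cite{Sha} and Blakley \cite{Bla} for threshold rules, and was extended to arbitrary monotone rules in \cite{ISN}. The central question of the area is how large the shares have to be.

A basic case is the one in which every minimal authorized coalition has two members. The parties are then the $n$ vertices of a graph $G$, and a coalition is authorized exactly when it contains an edge. The {\em information ratio} $\sigma(G)$ is the infimum, over all schemes and all secret lengths, of the size of the largest share divided by the size of the secret. Stinson \cite{Sti} proved that $\sigma(G)\leq (d+1)/2$ if $G$ has maximum degree $d$, and a covering theorem of Erd\H{o}s and Pyber \cite{EP} gives $\sigma(G)=O(n/\log n)$ for every graph.

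The known lower bounds are far smaller. Following the entropy method of Capocelli et al. \cite{CDGV}, van Dijk \cite{vD} and Blundo et al. \cite{BDDV} showed that Stinson's bound is tight for every $d$. Csirmaz \cite{Cube} showed that the $d$-dimensional cube has ratio $d/2$. Gyarmati and Ligeti \cite{GL} reduced the number of vertices needed to attain Stinson's bound to $2^d$, and Csirmaz and Ligeti \cite{CL} attained it with graphs of large girth. These results are listed in Table \ref{tab:known}. In each of them $n$ is at least exponential in $d$, so they give no more than $\sigma(G)=\Omega(\log n)$. To our knowledge, this is the best previous lower bound for general schemes; see \cite{CL,BF,Bei} for discussions of the gap.

It has therefore been open whether graphs require shares of polynomial size. There was evidence in both directions. Beimel, G\'al and Paterson \cite{BGP} proved a bound of $\Omega(\sqrt n)$ for linear schemes. For general schemes, polynomial bounds are known once minimal coalitions may have more than two members, by the works of Csirmaz \cite{Csi}, Beimel \cite{Bei} and Williamson \cite{Wil}. On the other hand, almost all graphs admit shares of size $n^{o(1)}$ \cite{BF}. Moreover, if privacy is required only against coalitions of size at most two, then every graph admits shares of size $n^{o(1)}$ for a one-bit secret \cite{LVW}, and a constant ratio for long secrets \cite{AA}.

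Our terminology comes from coded caching. Yan et al. \cite{YCTC} described caching schemes by arrays of stars and integers, called placement delivery arrays (PDAs). Wang, Cheng, Wan and Caire \cite{WCWC} showed that the $m$-fold Cartesian product of a suitable PDA has $m$ times its coded caching gain. Their key idea is to let one coordinate of the product be active while the other coordinates are placed in {\em star rows}, so that the factors do not interfere. We show that a similar pattern of stars makes entropy inequalities for different edges of a graph add up.

\begin{table}
\centering
\caption{Graphs with large information ratio.}\label{tab:known}
\begin{tabular}{|c|c|c|c|}
\hline
Graph & Number of vertices & Information ratio & Schemes covered\\ \hline
Degree $d$ \cite{vD,BDDV} & exponential in $d$ & $(d+1)/2$ & all\\ \hline
$d$-dimensional cube \cite{Cube} & $2^d$ & $d/2$ & all\\ \hline
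Maximum degree $d$ \cite{GL} & $2^d$ & $(d+1)/2$ & all\\ \hline
Degree $d$, girth $>\gamma$ \cite{CL} & tower of height $\Theta(d)$ & $(d+1)/2$ & all\\ \hline
Graph in \cite{BGP} & $n$ & $\Omega(\sqrt n)$ & linear\\ \hline\hline
Degree $d$, Theorem \ref{th:main} & $<6d^3$ & $(d+1)/2$ & all\\ \hline
Degree $d$, girth $>\gamma$, Theorem \ref{th:girth} & $d^{O(\gamma)}$ & $(d+1)/2$ & all\\ \hline
\end{tabular}
\end{table}

\subsection{Contributions}
We prove that some graphs require shares of polynomial size in every scheme. The results are of two kinds.
\begin{itemize}
\item {\bf A framework for lower bounds:} We describe a bipartite graph by an array of stars and marks. If the array has enough star rows, in the sense of Condition \ref{con:star}, then the total size of the shares is at least the number of marks times the size of the secret. We obtain such arrays by selecting polynomially many rows of a Cartesian product.
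\item {\bf Applications of the framework:} We construct $d$-regular graphs on fewer than $6d^3$ vertices that attain Stinson's bound. This improves the lower bound on the information ratio of $n$-vertex graphs from $\Omega(\log n)$ to $\Omega(n^{1/3})$, and that on the total share size from $\Omega(n\log n)$ to $\Omega(n^{4/3})$. We also obtain an exponential lower bound for fully robust conditional disclosure of secrets, attain Stinson's bound with girth greater than $\gamma$ on $d^{O(\gamma)}$ vertices, and determine the information ratio of every point-line incidence graph in the real plane up to an additive term of $2$.
\end{itemize}

Section \ref{sec:model} gives the model. Section \ref{sec:frame} develops the framework, and Section \ref{sec:app} applies it. Section \ref{sec:concl} states what remains open. The proofs of the lemmas and propositions are collected in the Appendices.

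{\bf Notations:}
\begin{itemize}
\item $[a:b]=\{a,a+1,\ldots,b\}$, and $\Z_q$ is the ring of integers modulo $q$.
\item Graphs are finite and simple. Random variables take finitely many values. $H$ and $I$ denote entropy and mutual information.
\item $\bP(u,v)$ is the entry of an array $\bP$ in row $u$ and column $v$.
\item For an ordered set $\cK$ and $v\in\cK$, we write $\cK_{<v}=\{w\in\cK \mid w<v\}$.
\item A graph $\widetilde G$ is a {\em cover} of $G$ if there is a surjective map $\pi$ from its vertices to those of $G$ that sends the neighbors of each vertex $x$ bijectively to the neighbors of $\pi(x)$.
\end{itemize}

\section{System Model}\label{sec:model}
Let $G=(V,E)$ be a graph, and let the secret be a random variable $\xi$ with $H(\xi)>0$. A scheme operates in two phases.
\begin{itemize}
\item {\bf Sharing phase:} A dealer generates shares $(X_v)_{v\in V}$ from $\xi$ by an arbitrary randomized map, and gives $X_v$ to party $v$.
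\item {\bf Reconstruction phase:} A coalition $A\subseteq V$ pools its shares $X_A=(X_v)_{v\in A}$ and tries to recover $\xi$.
\end{itemize}

\begin{definition}\label{def:scheme}
For $0\leq\epsilon<1/3$, a scheme is an {\em $\epsilon$-secure scheme for $G$} if the following hold.
\begin{enumerate}
\item[{\bf C1:}] $H(\xi|X_u,X_v)\leq\epsilon H(\xi)$ for every edge $uv$.
\item[{\bf C2:}] $I(\xi;X_A)\leq\epsilon H(\xi)$ for every independent set $A$.
\end{enumerate}
It is {\em perfect} if $\epsilon=0$. The information ratio and the average information ratio of $G$ are
\[
\sigma(G)=\inf\,\max_{v\in V}\frac{H(X_v)}{H(\xi)},\qquad
\bar\sigma(G)=\inf\,\frac{1}{|V|}\sum_{v\in V}\frac{H(X_v)}{H(\xi)},
\]
where the infima are over all perfect schemes for $G$. \hfill$\square$
\end{definition}

Clearly $\bar\sigma(G)\leq\sigma(G)$. A share has at least $H(X_v)$ bits, so lower bounds on entropy are also lower bounds on length. An $\epsilon$-secure scheme for $G$ restricts to an $\epsilon$-secure scheme for every induced subgraph of $G$.

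\begin{example}\label{ex:orient}
Orient the edges of $G$ so that every in-degree is at most $k$. Let $\xi$ and $(r_v)_{v\in V}$ be independent uniform bits. Party $v$ receives $r_v$, together with $\xi\oplus r_w$ for each arc $w\to v$. The ends of an edge can recover $\xi$. An independent set $A$ sees only bits $r_v$ with $v\in A$ and bits $\xi\oplus r_w$ with $w\notin A$, which are jointly independent of $\xi$. Hence $\sigma(G)\leq k+1$. \hfill$\square$
\end{example}

\begin{lemma}[\cite{Sti}]\label{lem:stinson}
If $G$ has maximum degree $d$, then $\sigma(G)\leq(d+1)/2$. \hfill$\square$
\end{lemma}

It is convenient to condition on the secret throughout. For $A,B,C\subseteq V$, define
\[
\hh(A|C)=\frac{H(X_A|X_C,\xi)}{H(\xi)},\qquad
\ii(A;B|C)=\frac{I(X_A;X_B|X_C,\xi)}{H(\xi)}.
\]
We omit $C$ when it is empty and write $v$ for $\{v\}$. These quantities obey the chain rule and the usual Shannon inequalities, and $\hh(v)\leq H(X_v)/H(\xi)$. Conditions C1 and C2 enter our lower bounds only through the next lemma. It is a form of the standard inequality of the entropy method \cite{CDGV,Csi}, and is proved in Appendix \ref{app:entropy} for completeness.

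\begin{lemma}\label{lem:edge}
Let $uv$ be an edge, and let $A\cup\{u\}$ and $A\cup\{v\}$ be independent sets. Then every $\epsilon$-secure scheme satisfies $\ii(u;v|A)\geq 1-3\epsilon$. \hfill$\square$
\end{lemma}

We describe bipartite graphs by arrays.
\begin{definition}
A {\em marked array} $\bP$ has a finite row set $\cF$, a finite linearly ordered column set $\cK$, and entries in $\{1,*,\circ\}$. A position $(u,v)$ with $\bP(u,v)=1$ is a {\em mark}. A bipartite graph with parts $\cF$ and $\cK$ {\em fits} $\bP$ if $uv$ is an edge whenever $\bP(u,v)=1$, and is not an edge whenever $\bP(u,v)=*$. If the symbol $\circ$ does not occur, then exactly one graph fits $\bP$, and it is denoted by $G(\bP)$. \hfill$\square$
\end{definition}

\section{A Framework for Lower Bounds via Cartesian Product}\label{sec:frame}
The framework consists of two theorems. We state both here and derive them in Sections \ref{sub:bound} and \ref{sub:constr}. The first turns an array into a lower bound.

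\begin{theorem}\label{th:bound}
Let $\bP$ be a marked array with $S$ marks that satisfies Condition \ref{con:star} of Section \ref{sub:bound}, and let $G=(V,E)$ fit $\bP$. Then every $\epsilon$-secure scheme for $G$ satisfies
\[
\sum_{x\in V}\hh(x)\geq \hh(V)+(1-3\epsilon)S.
\]
\end{theorem}

The second provides small arrays with many marks.

\begin{theorem}\label{th:array}
For any integers $m,g\geq2$, let $q=(m-1)(g-1)+1$. There is a $gq\times mq$ array $\bP_{m,g}$ with entries in $\{1,*\}$ that satisfies Condition \ref{con:star} and has exactly $m$ marks in each row and $g$ marks in each column. \hfill$\square$
\end{theorem}

\subsection{Derivation of the Bound in Theorem \ref{th:bound}}\label{sub:bound}
In \cite{WCWC}, a star row for an integer of a PDA is a row with a star in every column containing that integer. We use the same notion for an arbitrary set of columns.

\begin{definition}
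A row $u$ is a {\em star row} for $B\subseteq\cK$ if $\bP(u,v)=*$ for all $v\in B$. \hfill$\square$
\end{definition}

If $(u,v)$ is a mark and $u$ is a star row for $B$, then Lemma \ref{lem:edge} says that $u$ and $v$ have about one unit of information in common, even given $B$. The difficulty is that different marks may count the same unit, as happens in a complete bipartite graph. The following condition rules this out.

\begin{condition}\label{con:star}
One can assign a set $B(u,v)\subseteq\cK$ to each mark $(u,v)$ so that the following hold.
\begin{enumerate}
\item $B(u,v)\subseteq\cK_{<v}$.
\item If $(u,v)$ and $(u,v')$ are marks and $v<v'$, then $B(u,v)\cup\{v\}\subseteq B(u,v')$.
\item The marks of each column $v$ can be listed as $(u_1,v),\ldots,(u_k,v)$ so that, for every $j\in[2:k]$, we have $B(u_{j-1},v)\subseteq B(u_j,v)$ and $u_j$ is a star row for $B(u_{j-1},v)$. \hfill$\square$
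\end{enumerate}
\end{condition}

Fix $\bP$, $G$ and a scheme as in Theorem \ref{th:bound}. For each mark $(u,v)$, let
\[
\theta(u,v)=\ii\big(u;v\,|\,B(u,v)\big).
\]
We charge the amount $\theta(u,v)$ to row $u$, and the remainder of the unit belonging to this mark to column $v$. Since the sets $B(u,v)$ increase along every column and along every row, both kinds of charges telescope. This gives the next two lemmas, which are proved in Appendix \ref{app:entropy}.

\begin{lemma}\label{lem:col}
If column $v$ has $k$ marks, then
\[
(1-3\epsilon)k\leq \hh(v)-\hh(v|\cK_{<v})+\sum_{u:\,\bP(u,v)=1}\theta(u,v).
\]
\end{lemma}

\begin{lemma}\label{lem:row}
For every row $u$,
\[
\sum_{v:\,\bP(u,v)=1}\theta(u,v)\leq \hh(u)-\hh(u|\cK).
\]
\end{lemma}

Summing Lemma \ref{lem:col} over the columns and then applying Lemma \ref{lem:row} to each row, we get
\[
(1-3\epsilon)S\leq\sum_{x\in V}\hh(x)-\sum_{v\in\cK}\hh(v|\cK_{<v})-\sum_{u\in\cF}\hh(u|\cK).
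\]
The second sum equals $\hh(\cK)$, and the third is at least $\hh(\cF|\cK)$. Since $\hh(\cK)+\hh(\cF|\cK)=\hh(V)$, Theorem \ref{th:bound} is proved.

Condition \ref{con:star} holds for planar configurations and is inherited by covers. Both facts are proved in Appendix \ref{app:props}.

\begin{proposition}\label{pr:plane}
Let $\cF$ be a finite set of non-vertical lines and $\cK$ a finite set of points in $\mathbb R^2$. Order $\cK$ by abscissa, breaking ties arbitrarily. Let $\bP(u,v)$ be $1$, $*$ or $\circ$ according as $v$ lies on, above or below $u$. Then $\bP$ satisfies Condition \ref{con:star}. \hfill$\square$
\end{proposition}

\begin{proposition}\label{pr:cover}
Let $\bP$ have entries in $\{1,*\}$ and satisfy Condition \ref{con:star}. Then every cover of $G(\bP)$ equals $G(\widetilde\bP)$ for some array $\widetilde\bP$ satisfying Condition \ref{con:star}. \hfill$\square$
\end{proposition}

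\subsection{Construction of the Array in Theorem \ref{th:array}}\label{sub:constr}
\begin{definition}[\cite{WCWC}]
Let $\bP$ have row set $\cF$ and column set $\cK$. Its $m$-fold Cartesian product $\bP^m$ has rows $\mathbf f=(f_0,\ldots,f_{m-1})\in\cF^m$, columns $(\delta,c)\in[0:m-1]\times\cK$, and entries $\bP^m(\mathbf f,(\delta,c))=\bP(f_\delta,c)$. \hfill$\square$
\end{definition}

We call the columns with first coordinate $\delta$ {\em block} $\delta$. Our base array is $\mathbf D_q$, whose rows and columns are indexed by $\Z_q$, with $1$ on the diagonal and $*$ elsewhere. It is a PDA with a single integer. Each row of $\mathbf D_q^m$ has one mark in each block, so the number of marks in a row is multiplied by $m$. The whole product has $q^m$ rows, which is too many, and the next example shows how to select among them.

\begin{example}\label{ex:prod}
Let $m=q=3$. The full product $\mathbf D_3^3$ violates Condition \ref{con:star}: the rows $(0,0,0)$ and $(0,0,1)$ have marks in two common columns, which items 2) and 3) together forbid. Keep only the rows that are arithmetic progressions with difference $0$ or $1$:
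\[
\begin{array}{c|ccc|ccc|ccc}
 &(0,0)&(0,1)&(0,2)&(1,0)&(1,1)&(1,2)&(2,0)&(2,1)&(2,2)\\ \hline
(0,0,0)&1&*&*&1&*&*&1&*&*\\
(1,1,1)&*&1&*&*&1&*&*&1&*\\
(2,2,2)&*&*&1&*&*&1&*&*&1\\
(0,1,2)&1&*&*&*&1&*&*&*&1\\
(1,2,0)&*&1&*&*&*&1&1&*&*\\
(2,0,1)&*&*&1&1&*&*&*&1&*
\end{array}
\]
Consider column $v=(2,0)$. Its first mark is in row $u_1=(0,0,0)$, and we take $B(u_1,v)=\{(0,0),(1,0)\}$. Its second mark is in row $u_2=(1,2,0)$. This row keeps the last coordinate of $u_1$, and replaces each earlier coordinate by a star row of $\mathbf D_3$ for column $0$. Hence $u_2$ is a star row for $B(u_1,v)$. \hfill$\square$
\end{example}

In general, we move down a column of block $\delta$ by keeping coordinate $\delta$ and sending the earlier coordinates to star rows of the base array. This resembles the rule in \cite[Construction 1]{WCWC}. Our rule is applied $g-1$ times in succession, and each new coordinate must be a star row for all the columns used so far in its block. Shifting coordinate $\eta$ by $\eta-\delta$ at each step achieves this, and it maps arithmetic progressions to arithmetic progressions. So only $gq$ rows are needed.

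\begin{construction}\label{cs:array}
For $m,g\geq2$ and $q=(m-1)(g-1)+1$, let $\bP_{m,g}$ consist of the rows
\[
(b,\ b+a,\ \ldots,\ b+(m-1)a),\qquad (a,b)\in[0:g-1]\times\Z_q,
\]
of $\mathbf D_q^m$. Indexing these rows by $(a,b)$, we have
\begin{equation}\label{eq:array}
\bP_{m,g}\big((a,b),(\delta,c)\big)=
\begin{cases}1&\text{if } c=b+a\delta \text{ in }\Z_q,\\ *&\text{otherwise.}\end{cases}
\end{equation}
The columns are ordered by increasing block, and arbitrarily within a block. To the mark in row $u=(a,b)$ and column $v=(\delta,b+a\delta)$ we assign
\begin{equation}\label{eq:B}
B(u,v)=\big\{(\eta,b+j)\ \big|\ 0\leq\eta<\delta,\ j\in[a\eta:a\delta]\big\},
\end{equation}
where $j$ is an integer and $b+j$ is taken in $\Z_q$. \hfill$\square$
\end{construction}

The pattern \eqref{eq:array} is a cyclic version of the point-line grid of Elekes \cite{Ele}. Selecting the rows of a product from a linear code is also a known way to reduce subpacketization in coded caching \cite{TR}. The property needed here is the following, proved in Appendix \ref{app:array}.

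\begin{lemma}\label{lem:array}
The array $\bP_{m,g}$ with the sets \eqref{eq:B} satisfies Condition \ref{con:star}. \hfill$\square$
\end{lemma}

By \eqref{eq:array}, each row has one mark for each $\delta$, and each column has one mark for each $a$. Together with Lemma \ref{lem:array}, this proves Theorem \ref{th:array}.

\section{Applications of the Framework}\label{sec:app}
\subsection{Applications of Theorem \ref{th:bound}}
For a graph $G=(V,E)$, let $\rho(G)=\max_{\emptyset\neq U\subseteq V}e(U)/|U|$, where $e(U)$ is the number of edges inside $U$.

\begin{corollary}\label{co:plane}
If $G$ is the incidence graph of finitely many points and lines in $\mathbb R^2$, then $\rho(G)\leq\sigma(G)\leq\lceil\rho(G)\rceil+1$.
\end{corollary}
\begin{proof}
Rotate the plane so that no line is vertical. The subgraph induced by any $U\subseteq V$ fits an array of Proposition \ref{pr:plane} with $e(U)$ marks. By Theorem \ref{th:bound}, every perfect scheme has $\sum_{x\in U}\hh(x)\geq e(U)$, which gives the lower bound. By Hakimi's theorem \cite{Hak}, every graph $G$ has an orientation with all in-degrees at most $\lceil\rho(G)\rceil$. Example \ref{ex:orient} then gives the upper bound.
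\end{proof}

\subsection{Applications of Theorem \ref{th:array}}
The graph $G(\bP_{d,d})$ is $d$-regular and has fewer than $2d^3$ vertices, and Theorem \ref{th:bound} already shows that its average information ratio is at least $d/2$. To reach Stinson's bound exactly, we join copies in a cycle by perfect matchings. This device is taken from \cite{vD,BDDV,CL}.

\begin{construction}\label{cs:graph}
For $d\geq3$, take three disjoint copies of $G(\bP_{d-1,d-1})$, with row sets $\cF_j$ and column sets $\cK_j$ for $j\in\Z_3$. All six sets are labeled by $[0:d-2]\times\Z_q$, where $q=(d-2)^2+1$. The graph $G_d$ is obtained by joining each vertex of $\cK_j$ to the vertex of $\cF_{j+1}$ with the same label, for every $j\in\Z_3$. \hfill$\square$
\end{construction}

The following lemma is proved in Appendix \ref{app:graph}.

\begin{lemma}\label{lem:graph}
Let $G=(V,E)$ be $G_d$ or any cover of $G_d$. Then every $\epsilon$-secure scheme for $G$ satisfies $\sum_{x\in V}\hh(x)\geq(1-3\epsilon)\frac{d+1}{2}|V|$. \hfill$\square$
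\end{lemma}

Lemmas \ref{lem:stinson} and \ref{lem:graph} give our main result.

\begin{theorem}\label{th:main}
For every $d\geq3$, the graph $G_d$ is bipartite and $d$-regular, has $6(d-1)((d-2)^2+1)<6d^3$ vertices, and satisfies
\[
\sigma(G_d)=\bar\sigma(G_d)=\frac{d+1}{2}.
\]
\end{theorem}

\begin{corollary}\label{co:n}
For every $n\geq162$ there is an explicit bipartite graph on $n$ vertices for which every $\epsilon$-secure scheme satisfies
\[
\max_v H(X_v)\geq\frac{1-3\epsilon}{4}\,n^{1/3}H(\xi),\qquad
\sum_v H(X_v)\geq\frac{1-3\epsilon}{8}\,n^{4/3}H(\xi).
\]
\end{corollary}
\begin{proof}
Let $d=\lfloor(n/6)^{1/3}\rfloor\geq3$, so that $(d+1)/2>(n/48)^{1/3}>n^{1/3}/4$. Take as many disjoint copies of $G_d$ as fit on $n$ vertices, and leave the other vertices isolated. The copies contain at least $n/2$ vertices. Apply Lemma \ref{lem:graph} to each copy.
\end{proof}

Lemma \ref{lem:graph} allows us to pass to covers at no loss. Appendix \ref{app:girth} proves the following by the method of Margulis \cite{Mar}.

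\begin{lemma}\label{lem:girth}
For all integers $d,\gamma\geq3$, the graph $G_d$ has a cover with girth greater than $\gamma$ and at most $d^{41\gamma}$ vertices. \hfill$\square$
\end{lemma}

A cover of $G_d$ is bipartite and $d$-regular, so Lemmas \ref{lem:stinson}, \ref{lem:graph} and \ref{lem:girth} yield the next theorem.

\begin{theorem}\label{th:girth}
For all integers $d,\gamma\geq3$ there is a $d$-regular bipartite graph $G$ with girth greater than $\gamma$ and at most $d^{41\gamma}$ vertices such that $\sigma(G)=\bar\sigma(G)=(d+1)/2$. \hfill$\square$
\end{theorem}

Our last application concerns conditional disclosure of secrets (CDS) \cite{GIKM}. Let $\varphi:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$ be a predicate. Two servers know $\xi$ and a common random string, and hold inputs $x$ and $y$ respectively. Each sends one message to a referee who knows $x$ and $y$. The messages must determine $\xi$ if $\varphi(x,y)=1$, and be independent of $\xi$ otherwise. The protocol is {\em fully robust} \cite{ABNP} if, whenever $\varphi$ vanishes on $Z_1\times Z_2$, the messages of the first server for all $x\in Z_1$ and of the second for all $y\in Z_2$, computed with the same random string, are jointly independent of $\xi$.

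\begin{corollary}\label{co:cds}
For every $\ell\geq3$ there is an explicit predicate on $\ell$-bit inputs for which every fully robust CDS protocol has a message of entropy at least $\frac12\lfloor2^{\ell/3}\rfloor H(\xi)$.
\end{corollary}
\begin{proof}
Let $d=\lfloor2^{\ell/3}\rfloor\geq 2$. The array $\bP_{d,d}$ has fewer than $d^3\leq2^\ell$ rows and as many columns. Encode its rows as inputs $x$ and its columns as inputs $y$. Let $\varphi=1$ on the marks and $\varphi=0$ on all other pairs, including those with an unused input. The messages of a fully robust protocol form a perfect scheme for the $d$-regular graph $G(\bP_{d,d})$. By Theorem \ref{th:bound}, their average entropy is at least $\frac d2H(\xi)$.
\end{proof}

\subsection{Comparison with Existing Bounds}
\begin{itemize}
\item {\bf The graphs in Theorem \ref{th:main}.} Table \ref{tab:size} compares their size with that of the graphs in \cite{GL} having the same maximum degree and the same ratio. In terms of $n$, the exponent $1/3$ is smaller than the exponent $1/2$ of \cite{BGP}, but it requires no linearity.
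\item {\bf The graphs in Theorem \ref{th:girth}.} The size of the construction in \cite{CL} is a tower of exponentials, and its authors ask whether their family contains graphs of girth greater than $\gamma$ on about $d^\gamma$ vertices. We do not address that particular family. Theorem \ref{th:girth} shows that $d^{O(\gamma)}$ vertices suffice for the same degree, girth and ratio. This is optimal up to the constant in the exponent, since a $d$-regular graph of girth greater than $\gamma$ has at least $(d-1)^{\lfloor\gamma/2\rfloor}$ vertices.
\item {\bf The predicate in Corollary \ref{co:cds}.} The earlier bounds for graphs give only $\Omega(\ell)$ for general fully robust protocols. Without robustness, every predicate has a protocol with messages of $2^{O(\sqrt{\ell\log\ell})}$ bits for a one-bit secret \cite{LVW}, and of at most four bits per secret bit for long secrets \cite{AA}. Thus full robustness can cost an exponential factor.
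\end{itemize}

\begin{table}
\centering
\caption{Number of vertices used to attain Stinson's bound.}\label{tab:size}
\begin{tabular}{|c|c|c|c|}
\hline
Maximum degree $d$ & Ratio & Graph in \cite{GL} & Graph $G_d$\\ \hline
$20$ & $10.5$ & $1{,}048{,}576$ & $37{,}050$\\ \hline
$50$ & $25.5$ & $\approx1.1\times10^{15}$ & $677{,}670$\\ \hline
$100$ & $50.5$ & $\approx1.3\times10^{30}$ & $5{,}705{,}370$\\ \hline
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:concl}
We constructed graphs, described by Cartesian products and star rows, in which every edge adds the size of the secret to the total size of the shares. It follows that the worst-case information ratio of $n$-vertex graphs is $n^{\Theta(1)}$, and that Stinson's bound is attained on $O(d^3)$ vertices.

We have not determined the optimal exponent, which lies between $1/3$ and $1$. Incidence graphs of points and lines in the real plane cannot improve it, since the Szemer\'edi--Trotter theorem \cite{ST} gives $\rho(G)=O(n^{1/3})$ in Corollary \ref{co:plane}. A natural next question is whether the bound $\Omega(\sqrt n)$ for linear schemes holds for all schemes.

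\appendices
\section{Proofs of Lemmas \ref{lem:edge}, \ref{lem:col} and \ref{lem:row}}\label{app:entropy}
\begin{proof}[Proof of Lemma \ref{lem:edge}]
Expanding $I(X_u;X_v,\xi|X_A)$ by the chain rule in both orders gives
\[
I(X_u;X_v|X_A,\xi)=I(X_u;X_v|X_A)+I(X_u;\xi|X_A,X_v)-I(X_u;\xi|X_A).
\]
The first term on the right is nonnegative. By C2 for $A\cup\{v\}$ and by C1,
\[
I(X_u;\xi|X_A,X_v)=H(\xi|X_A,X_v)-H(\xi|X_A,X_u,X_v)\geq(1-2\epsilon)H(\xi).
\]
By C2 for $A\cup\{u\}$, we have $I(X_u;\xi|X_A)\leq I(\xi;X_A,X_u)\leq\epsilon H(\xi)$. Dividing by $H(\xi)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:col}]
List the marks of column $v$ as in item 3) of Condition \ref{con:star}. Put $B_0=\emptyset$ and $B_j=B(u_j,v)$ for $j\in[1:k]$. Fix $j\in[1:k]$. The set $B_{j-1}\cup\{v\}$ is independent because it consists of columns. The set $B_{j-1}\cup\{u_j\}$ is independent because $u_j$ is a star row for $B_{j-1}$. Lemma \ref{lem:edge} and the inclusion $B_{j-1}\subseteq B_j$ give
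\begin{align*}
1-3\epsilon&\leq\hh(v|B_{j-1})-\hh(v|B_{j-1}\cup\{u_j\})\\
&\leq\hh(v|B_{j-1})-\hh(v|B_j\cup\{u_j\})\\
&=\hh(v|B_{j-1})-\hh(v|B_j)+\theta(u_j,v).
\end{align*}
Summing over $j$, we obtain
\[
(1-3\epsilon)k\leq\hh(v)-\hh(v|B_k)+\sum_{j=1}^k\theta(u_j,v),
\]
which also holds when $k=0$. By item 1), $B_k\subseteq\cK_{<v}$, and so $\hh(v|B_k)\geq\hh(v|\cK_{<v})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:row}]
Let the marks of row $u$ be in the columns $v_1<\cdots<v_t$. Put $C_j=B(u,v_j)$ for $j\in[1:t]$, and $C_{t+1}=\cK$. By item 2) of Condition \ref{con:star}, $C_j\cup\{v_j\}\subseteq C_{j+1}$ for all $j\in[1:t]$. Hence
\[
\theta(u,v_j)=\hh(u|C_j)-\hh(u|C_j\cup\{v_j\})\leq\hh(u|C_j)-\hh(u|C_{j+1}).
\]
The sum over $j$ is at most $\hh(u|C_1)-\hh(u|\cK)\leq\hh(u)-\hh(u|\cK)$.
\end{proof}

\section{Proofs of Propositions \ref{pr:plane} and \ref{pr:cover}}\label{app:props}
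\begin{proof}[Proof of Proposition \ref{pr:plane}]
For a point $v$ on a line $u$, let $B(u,v)$ consist of the points of $\cK$ that lie strictly to the left of $v$ and on or above $u$. Item 1) is immediate. Item 2) holds because distinct points of a non-vertical line have distinct abscissas. For item 3), list the lines through $v$ as $u_1,\ldots,u_k$ by increasing slope. Strictly to the left of $v$, the line $u_j$ lies strictly below $u_{j-1}$. So every point of $B(u_{j-1},v)$ lies strictly above $u_j$. This gives both the inclusion and the star row property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cover}]
Let $\pi$ be the covering map. The cover is bipartite with parts $\pi^{-1}(\cF)$ and $\pi^{-1}(\cK)$. Let $\widetilde\bP$ have $1$ at its edges and $*$ elsewhere, and order the columns so that $\pi(v)<\pi(v')$ implies $v<v'$. If $(u,v)$ is a mark of $\widetilde\bP$, then $(\pi(u),\pi(v))$ is a mark of $\bP$, and we put
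\[
\widetilde B(u,v)=\pi^{-1}\big(B(\pi(u),\pi(v))\big).
\]
\begin{itemize}
\item Item 1) follows from the choice of the order.
\item If $v<v'$ are neighbors of $u$, then $\pi(v)\neq\pi(v')$, and so $\pi(v)<\pi(v')$. Taking preimages in item 2) for $\bP$ gives item 2) for $\widetilde\bP$.
\item The marks of column $v$ correspond bijectively to those of column $\pi(v)$. List them in the same order. The inclusions of item 3) are preserved by preimages. If $u_j$ had a neighbor in $\widetilde B(u_{j-1},v)$, then $\pi(u_j)$ would have a neighbor in $B(\pi(u_{j-1}),\pi(v))$, contrary to item 3) for $\bP$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Lemma \ref{lem:array}}\label{app:array}
\begin{proof}
We check the three items of Condition \ref{con:star}.
\begin{itemize}
\item Every column in \eqref{eq:B} lies in a block $\eta<\delta$. So item 1) holds.
\item Let $u=(a,b)$, $v=(\delta,b+a\delta)$ and $v'=(\delta',b+a\delta')$ with $\delta<\delta'$. For $\eta<\delta$ we have $[a\eta:a\delta]\subseteq[a\eta:a\delta']$, and thus $B(u,v)\subseteq B(u,v')$. Taking $\eta=\delta$ and $j=a\delta$ in the definition of $B(u,v')$ shows that $v\in B(u,v')$. So item 2) holds.
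\item The marks of column $v=(\delta,c)$ are in the rows $u_a=(a,c-a\delta)$ for $a\in[0:g-1]$. List them by increasing $a$. Substituting $i=a\delta-j$ in \eqref{eq:B} gives
\[
B(u_a,v)=\big\{(\eta,c-i)\ \big|\ 0\leq\eta<\delta,\ i\in[0:a(\delta-\eta)]\big\}.
\]
These sets increase with $a$. Now let $a\geq1$, and consider a column $(\eta,c-i)$ of $B(u_{a-1},v)$, where $\eta<\delta$ and $0\leq i\leq(a-1)(\delta-\eta)$. The only mark of $u_a$ in block $\eta$ is in column $(\eta,c-a(\delta-\eta))$. Since
\[
0\leq i<a(\delta-\eta)\leq(g-1)(m-1)=q-1,
\]
the integers $i$ and $a(\delta-\eta)$ are different modulo $q$. Hence $u_a$ has a star in column $(\eta,c-i)$. So item 3) holds.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Lemma \ref{lem:graph}}\label{app:graph}
\begin{proof}
Let $\pi$ be the covering map from $G$ to $G_d$, which is the identity if $G=G_d$. For $j\in\Z_3$, put
\[
V_j=\pi^{-1}(\cF_j\cup\cK_j),\qquad W_j=\pi^{-1}(\cF_{j+1}\cup\cK_{j-1}).
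\]
In $G_d$, all neighbors of $\cK_{j-1}$ lie in $\cF_{j-1}\cup\cF_j$, which is disjoint from $\cF_{j+1}$. So $\cF_{j+1}\cup\cK_{j-1}$ is independent, and hence so is $W_j$. By Construction \ref{cs:graph}, each vertex of $\cF_j\cup\cK_j$ has exactly one neighbor in $\cF_{j+1}\cup\cK_{j-1}$, and conversely. The same then holds for $V_j$ and $W_j$.

We can therefore write $V_j=\{x_1,\ldots,x_N\}$ and $W_j=\{y_1,\ldots,y_N\}$, where $x_sy_t$ is an edge exactly when $s=t$. Put $Y_t=\{y_1,\ldots,y_{t-1}\}$. Both $Y_t\cup\{x_t\}$ and $Y_t\cup\{y_t\}$ are independent. By the chain rule and Lemma \ref{lem:edge},
\begin{equation}\label{eq:match}
\hh(V_j)\geq\ii(V_j;W_j)=\sum_{t=1}^N\ii(V_j;y_t|Y_t)\geq\sum_{t=1}^N\ii(x_t;y_t|Y_t)\geq(1-3\epsilon)N.
\end{equation}

The subgraph induced by $V_j$ is a cover of $G(\bP_{d-1,d-1})$, so it has $(d-1)N/2$ edges. By Theorem \ref{th:array} and Proposition \ref{pr:cover}, it is the graph of an array that satisfies Condition \ref{con:star} and has one mark for each edge. Theorem \ref{th:bound} and \eqref{eq:match} now give
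\[
\sum_{x\in V_j}\hh(x)\geq(1-3\epsilon)\Big(N+\frac{(d-1)N}{2}\Big)=(1-3\epsilon)\frac{d+1}{2}|V_j|.
\]
The sets $V_0,V_1,V_2$ partition $V$, so adding the three inequalities proves the lemma.
\end{proof}

\section{Proof of Lemma \ref{lem:girth}}\label{app:girth}
\begin{proof}
By Sanov's theorem \cite{San}, the integer matrices
\[
T=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad U=\begin{pmatrix}1&0\\2&1\end{pmatrix}
\]
freely generate a free group of rank two. Number the edges of $G_d$ from $1$ to $k$, where $k<3d^4$. For $j\in[1:k]$, let
\[
M_j=T^jUT^{-j}=\begin{pmatrix}1+4j&-8j^2\\2&1-4j\end{pmatrix}.
\]
Let $Q=d^{13\gamma}$ and $\Gamma=\mathrm{SL}_2(\Z_Q)$, so that $|\Gamma|\leq Q^3$. Define a graph on $V(G_d)\times\Gamma$ as follows. If edge $j$ joins row $u$ to column $v$, then join $(u,\alpha)$ to $(v,\alpha M_j)$ for every $\alpha\in\Gamma$. Projection to the first coordinate makes this graph a cover of $G_d$. It has at most $6d^3\cdot d^{39\gamma}\leq d^{41\gamma}$ vertices.

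Suppose that it has a cycle of length $t\leq\gamma$. The projection of the cycle is a closed walk along edges $j_1,\ldots,j_t$. Consecutive edges of this walk are different, because the projection is injective on each neighborhood. For suitable signs $e_1,\ldots,e_t\in\{1,-1\}$, the matrix
\[
M=M_{j_1}^{e_1}\cdots M_{j_t}^{e_t}=T^{j_1}U^{e_1}T^{j_2-j_1}U^{e_2}\cdots U^{e_t}T^{-j_t}
\]
is then congruent to the identity modulo $Q$. The right side is a nonempty reduced word in $T$ and $U$, so $M$ is not the identity over $\Z$.

In each row of $M_j^{\pm1}$, the absolute values of the entries sum to at most $13k^2<117d^8<d^{13}/2$. The maximum absolute row sum is submultiplicative, so every entry of $M$ has absolute value less than $Q/2$. An integer matrix with this property that is congruent to the identity modulo $Q$ equals the identity. This is a contradiction.
\end{proof}

\end{document}
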